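\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,theorem}

\theoremstyle{change}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\qed}{\nobreak\hfill$\square$}
\newenvironment{proof}{\noindent{\bf Proof}\ }{\qed\bigskip}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FFTD}{\mathbb{F}T^{\Delta}}

\title{Local Galois groups, character defects\\ and functorial equivalence of blocks}
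\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\QQ_p$ with absolute Galois group $\Gamma_K$. We prove a $p$-adic Frobenius--Schur formula: for every finite solvable group $G$, the number of homomorphisms $\Gamma_K\to G$ is a sum over the $K$-valued irreducible characters of $G$, whose terms depend only on defects and Hasse invariants. This gives the number of Galois extensions of any $p$-adic field with any prescribed group. Using diagonal $p$-permutation functors, we distribute these homomorphisms over the blocks of an arbitrary finite group, and we prove that the blockwise formula is equivalent to Dade's projective conjecture.

We also deduce from the recent proof of Alperin's weight conjecture that stably functorially equivalent blocks are functorially equivalent. Finally, we show that functorially equivalent blocks can have nonisomorphic fusion systems.
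\end{abstract}

{\small\hspace{2ex}\textbf{MSC2020:} 11S20, 11S25, 20C15, 20C20, 20J15.}

\section{Introduction}

The conjectures of Dade \cite{Da94} and Robinson \cite{R96} predict that the number of irreducible characters of each defect in a $p$-block is determined by $p$-local subgroups. They contain the conjectures of McKay and Alperin. Navarro \cite{N04} and Turull \cite{T17} found that predictions of this kind should also respect the Galois group of $\QQ_p$ and the $p$-adic Schur indices. One purpose of equivalences between blocks is to uncover the structure behind such coincidences.

Let $k$ and $\FF$ be algebraically closed fields of characteristic $p$ and $0$. Bouc and Y\i lmaz \cite{BY22} attach a diagonal $p$-permutation functor over $\FF$ to each block idempotent $b$ of a group algebra $kG$, and call two blocks {\em functorially equivalent} if their functors are isomorphic. In \cite{BY23} they introduce a stable version. They show that stably functorially equivalent blocks are functorially equivalent exactly when they have the same number of simple modules. With Boltje, they express Alperin's weight conjecture as an identity between these functors \cite{BBY25a}. That conjecture has since been proved in the preprint \cite{O26}, by counting branched covers of curves of genus one. These results do not distinguish between characters of different positive defects.

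The simple functors are indexed by means of extensions of cyclic $p'$-groups by $p$-groups, and inertia groups of $p$-adic fields have the same shape. In this paper we show that character defects are detected by counting local Galois representations.

Let $K$ be a finite extension of $\QQ_p$, with absolute Galois group $\Gamma_K$, and put $q=p^{[K:\QQ_p]}$. The {\em defect} of $\chi\in\Irr(G)$ is given by $p^{d(\chi)}=(|G|/\chi(1))_p$, so the normalized absolute value of $\chi(1)/|G|$ is $q^{d(\chi)}$. Let $\Irr_K(G)$ be the set of irreducible characters with values in $K$. Such a character $\chi$ corresponds to a central simple factor $A_\chi$ of $KG$, and we put $\eps_K(\chi)=\exp(2\pi i\,\mathrm{inv}_K A_\chi)$. All homomorphisms from profinite groups are continuous. The main result is as follows.

\begin{theorem}\label{thm formula}
For every finite extension $K$ of $\QQ_p$ and every finite solvable group $G$, one has
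\begin{align}\label{eqn formula}
\frac{|\Hom(\Gamma_K,G)|}{|G|}=\sum_{\chi\in\Irr_K(G)}\eps_K(\chi)\left|\frac{\chi(1)}{|G|}\right|_K .
\end{align}
\end{theorem}

Read over $\mathbb{C}$, the same formula says that $\sum\chi(1)^2=|G|$. Read over $\mathbb{R}$, it is the Frobenius--Schur count of the solutions of $g^2=1$. We prove it more generally for extensions of $\Gamma_K$ by $G$ equipped with a $2$-cocycle (Theorem~\ref{thm twisted}). Finite quotients of $\Gamma_K$ are solvable, so the following corollary covers all Galois groups over $K$.

\begin{corollary}\label{cor count}
Let $G$ be a finite solvable group, and let $\mu$ be the M\"obius function of its subgroup lattice. The number of Galois extensions of $K$ in $\Kb$ with group isomorphic to $G$ is
\begin{align*}
\frac{1}{|\Aut(G)|}\sum_{H\le G}\mu(H,G)\,|H|\sum_{\chi\in\Irr_K(H)}\eps_K(\chi)\,q^{d(\chi)}\,.
\end{align*}
\end{corollary}

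For $p$-groups this number was found by Shafarevich \cite{S47} and Yamagishi \cite{Y95}. Yamagishi's answer is a sum over characters, which Ben-Bassat and Gropper \cite{BG25} explain by analogy with Mednykh's formula for surface groups. For other groups and odd $p$, Roe \cite{Roe19} gives an algorithm based on a presentation of $\Gamma_K$. We know of no earlier general formula. As an example, for $K=\QQ_2$ and $G=Q_8$ the right side of (\ref{eqn formula}) is $4\cdot 8-4=28$, and one recovers the six quaternion extensions of $\QQ_2$.

Now let $G$ be any finite group. Call $K$ {\em large} for $G$ if it contains a root of unity of order $|G|$; then all characters have values in $K$ and $\eps_K=1$. For such $K$ we define the {\em mass} $\mu_K(G,b)$ of a block $b$ as a trace of Frobenius on its diagonal $p$-permutation functor (Definition~\ref{def mass}). The blockwise form of (\ref{eqn formula}) is
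\begin{align}\label{eqn block}
\mu_K(G,b)=\sum_{\chi\in\Irr(G,b)}q^{d(\chi)}\,.
\end{align}

\begin{theorem}\label{thm mass}
{\rm (i)} If $K$ is large for $G$, then $\sum_b\mu_K(G,b)=|\Hom(\Gamma_K,G)|/|G|$ and
\begin{align*}
\mu_K(G,b)=\sum_{d\ge0}m_d(b)\,q^d\,,
\end{align*}
where the integers $m_d(b)$, defined in Section~\ref{sec prelims}{\rm (d)}, do not depend on $K$.

\smallskip
{\rm (ii)} Formula {\rm(\ref{eqn block})} holds for all $p$-blocks and all large fields if and only if Robinson's ordinary weight conjecture holds for all $p$-blocks, or equivalently, Dade's projective conjecture holds for all $p$-blocks.
\end{theorem}

We expect (\ref{eqn formula}) and (\ref{eqn block}) to hold for all finite groups. We do not prove this, and so we do not prove Dade's conjecture. The results above are independent of \cite{O26} and of the classification of finite simple groups. The next corollary and Theorem~\ref{thm stable}(i) use the main theorem of the preprint \cite{O26}.

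\begin{corollary}\label{cor cases}
{\rm (i)} A block satisfies {\rm(\ref{eqn block})} for all large $K$ if and only if it satisfies the ordinary weight conjecture. In particular {\rm(\ref{eqn block})} holds for blocks with abelian defect groups and for blocks of $p$-solvable groups.

\smallskip
{\rm (ii)} For every block, {\rm(\ref{eqn block})} holds modulo $q(q-1)$.

\smallskip
{\rm (iii)} For every finite group, the ratio of the two sides of {\rm(\ref{eqn formula})} tends to $1$ when $K$ is large and $[K:\QQ_p]\to\infty$.
\end{corollary}

The invariants that define the mass also settle two problems about functorial equivalence. Part (i) below removes the condition on simple modules from \cite[Theorem~1.2(i)]{BY23}. Part (ii) answers a question raised in \cite{BBY25b}.

\begin{theorem}\label{thm stable}
{\rm (i)} Blocks that are stably functorially equivalent over $\FF$ are functorially equivalent over $\FF$. They have the same mass over every field that is large for both groups.

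\smallskip
{\rm (ii)} For every prime $p$, there are principal blocks with elementary abelian defect groups that are functorially equivalent over $\FF$ and have nonisomorphic fusion systems.
\end{theorem}

Section~\ref{sec prelims} collects the results that we quote. Theorem~\ref{thm formula} and Corollary~\ref{cor count} are proved in Section~\ref{sec formula}. Section~\ref{sec mass} defines the mass and contains the proofs of Theorem~\ref{thm mass} and Corollary~\ref{cor cases}. Theorem~\ref{thm stable} is proved in Section~\ref{sec stable}.

\section{Preliminaries}\label{sec prelims}

{\rm (a)} Write $\Gamma=\Gamma_K$, and $\eps(\beta)=\exp(2\pi i\,\mathrm{inv}_K\beta)$ for $\beta\in\Br(K)=H^2(\Gamma,\Kb^\times)$. The group $\Gamma$ is topologically finitely generated. By \cite{I55} it is a semidirect product $W\rtimes T$, where $W$ is the wild inertia group, a pro-$p$ group. The profinite group $T$ has generators $\phi,\tau$ and one relation $\phi\tau\phi^{-1}=\tau^f$, where $f$ is the order of the residue field. The order of $\tau$ is prime to $p$.

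For a finite $\Gamma$-module $V$ put $V^*=\Hom(V,\Kb^\times)$. By Tate's theorems \cite[7.2.6, 7.3.1]{NSW08}, the cup product $H^j(K,V)\times H^{2-j}(K,V^*)\to\Br(K)$ is a perfect pairing, and
\begin{align}\label{eqn euler}
|H^1(K,V)|=|H^0(K,V)|\,|H^2(K,V)|\,q^{v_p(|V|)}\,.
\end{align}
Let $F$ be a totally imaginary number field and $V$ a finite Galois module over $F$. Let $\Sigma$ be a finite set of finite places containing those that divide $|V|$ and those at which $V$ is ramified. Let $\Gamma_{F,\Sigma}$ be the group of the maximal extension unramified outside $\Sigma$. By the Poitou--Tate theorem \cite[8.6.10]{NSW08}, the images of $H^1(\Gamma_{F,\Sigma},V)$ and $H^1(\Gamma_{F,\Sigma},V^*)$ in the sums over $\Sigma$ of the local cohomology groups are the orthogonal complements of each other.

\smallskip
{\rm (b)} Let $A$ be a finite abelian group. Let $\psi$ be a function from $A$ to the complex roots of unity such that $\psi(x+y)\psi(x)^{-1}\psi(y)^{-1}$ is a perfect pairing. Then $\sum_x\psi(x)$ has absolute value $|A|^{1/2}$. If $\psi=1$ on a subgroup $\Lambda$ with $\Lambda=\Lambda^\perp$, then $\sum_x\psi(x)=|A|^{1/2}$, because the sum over any other coset of $\Lambda$ vanishes.

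\smallskip
{\rm (c)} Let $E$ be a profinite group with a homomorphism to $\Gamma$, and let $\alpha\in Z^2(E,\Kb^\times)$ be a normalized continuous cocycle. An {\em $\alpha$-representation} of $E$ is a finite-dimensional $\Kb$-space with semilinear bijections $r(x)$, for $x\in E$, such that $r(x)r(y)=\alpha(x,y)r(xy)$ and every vector is fixed by an open subgroup. Taking determinants shows that its dimension kills the class of $\alpha$.

Let $N$ be a finite normal subgroup of $E$ with trivial image in $\Gamma$. The group $E$ acts semilinearly on the twisted group algebra $\Kb_\alpha N$, and hence on its set $\Irr_\alpha(N)$ of irreducible characters. Let $\theta\in\Irr_\alpha(N)$ have module $Y_\theta$ and stabilizer $E_\theta$. By Schur's lemma, a choice of intertwining operators extends $Y_\theta$ to an $\alpha\beta_\theta^{-1}$-representation of $E_\theta$, for a cocycle $\beta_\theta$ of $E_\theta/N$ whose class is unique. The choice can be made continuously, since $Y_\theta$ and $\alpha$ are defined over a finite extension of $K$. The same construction works over any base field of characteristic $0$ and commutes with extension of that field.

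\smallskip
{\rm (d)} A {\em chain} of $G$ is a sequence $\sigma=(Q_0<\dots<Q_n)$ of $p$-subgroups, where $Q_0$ may be trivial. Put $|\sigma|=n$, let $G_\sigma$ be the stabilizer of $\sigma$, and put $b_\sigma=\br_{Q_n}(b)$, where $\br$ is the Brauer homomorphism. Let $\Irr^d$ denote the irreducible characters of defect $d$. For an algebra $B$, let $l(B)$ and $z(B)$ be its numbers of simple and of projective simple modules. Set
\begin{align*}
m_d(b)=\sum_{(\sigma,\theta)}(-1)^{|\sigma|}\,l(kG_{\sigma,\theta}\,b_\sigma)\,,\qquad
w_d(b)=\sum_{(\sigma,\theta)}(-1)^{|\sigma|}\,z\big(k[G_{\sigma,\theta}/Q_0]\,\overline{b_\sigma}\big)\,.
\end{align*}
Both sums run over the $G$-orbits of pairs formed by a chain $\sigma$ and a character $\theta\in\Irr^d(Q_0)$, and $G_{\sigma,\theta}$ is the stabilizer of the pair.

The {\em ordinary weight conjecture} \cite{R96,R04} states that $|\Irr^d(G,b)|=w_d(b)$ for all $d$. It is often written with chains whose terms are normal in $Q_n$; the other chains cancel as in \cite[Section~3]{KR89}. As a statement about all blocks, it is equivalent to Dade's projective conjecture \cite{E04} and it implies Alperin's weight conjecture; see \cite[Section~2]{KLLS19}.

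{\em Alperin's weight conjecture}, which is \cite[Theorem~1.1]{O26}, states that
\begin{align}\label{eqn awc}
l(kHe)=\sum_R z\big(k[N_H(R)/R]\,\overline{\br_R(e)}\big)
\end{align}
for every finite group $H$ and every central idempotent $e$ of $kH$. Here $R$ runs over the $p$-subgroups of $H$ up to conjugacy. By \cite[Theorem~3.8]{KR89}, it is equivalent to the equality $m_0(b)=|\Irr^0(G,b)|$ for all blocks.

\smallskip
{\rm (e)} Let $T(G)$ be the ring of $p$-permutation $kG$-modules. For a $p$-subgroup $P$ and a $p'$-element $s\in N_G(P)$, the {\em species} at $(P,s)$ sends a module $X$ to the Brauer character value at $s$ of the Brauer quotient $X[P]$. The species identify $\FF T(G)$ with the algebra of $G$-invariant functions on such pairs \cite{BT10}. The span $\FFTD(G,H)$ of the $p$-permutation bimodules with twisted diagonal vertices corresponds to the functions supported on pairs with twisted diagonal $P\le G\times H$.

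By \cite[Lemma~4.3]{BY23}, blocks $(G,b)$ and $(H,c)$ are stably functorially equivalent over $\FF$ if and only if there are $\omega\in b\FFTD(G,H)c$ and $\omega'\in c\FFTD(H,G)b$ such that $\omega\omega'-[kGb]$ and $\omega'\omega-[kHc]$ are linear combinations of projective bimodules. We write $i_g$ for conjugation by $g$.

\section{The Frobenius--Schur formula over local fields}\label{sec formula}

In this section we prove a twisted form of Theorem~\ref{thm formula}, which is suited to induction.

\begin{definition}
A {\em datum} over $K$ with kernel $G$ is a pair $(E,\alpha)$, where $1\to G\to E\to\Gamma\to1$ is an extension of profinite groups with $G$ finite, and $\alpha\in Z^2(E,\Kb^\times)$. Put
\begin{align*}
Z(E,\alpha)=\frac1{|G|}\sum_s\eps(s^*\alpha)\,,\qquad
S(E,\alpha)=\sum_\chi\eps(\beta_\chi)\left|\frac{\chi(1)}{|G|}\right|_K ,
\end{align*}
where $s$ runs over the homomorphic sections $\Gamma\to E$, and $\chi$ over the $E$-stable elements of $\Irr_\alpha(G)$. The datum is {\em balanced} if $Z(E,\alpha)=S(E,\alpha)$.
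\end{definition}

Both numbers depend only on the class of $\alpha$. Multiplying $\alpha$ by the inflation of $\beta\in\Br(K)$ multiplies both by $\eps(\beta)$. A datum with trivial kernel is balanced.

\begin{theorem}\label{thm twisted}
Every datum with solvable kernel is balanced.
\end{theorem}

\begin{lemma}\label{lem fubini}
Let $N\le G$ be normal in $E$. For a section $\bar s$ of $E/N\to\Gamma$, let $E_{\bar s}$ be the preimage of $\bar s(\Gamma)$ in $E$. Suppose that all data $(E_{\bar s},\alpha)$ are balanced, and that $(E_\theta/N,\beta_\theta)$ is balanced for each $\theta\in\Irr_\alpha(N)$ with $E=GE_\theta$. Then $(E,\alpha)$ is balanced.
\end{lemma}
\begin{proof}
A character $\theta$ is $E_{\bar s}$-stable if and only if $\bar s(\Gamma)\le E_\theta/N$, and its Brauer class is then $\bar s^*\beta_\theta$. Sorting the sections of $E$ by their images in $E/N$, we get
\begin{align*}
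Z(E,\alpha)&=\frac1{|G:N|}\sum_{\bar s}S(E_{\bar s},\alpha)
=\frac1{|G:N|}\sum_\theta\left|\frac{\theta(1)}{|N|}\right|_K\ \sum_{\bar s:\Gamma\to E_\theta/N}\eps(\bar s^*\beta_\theta)\\
&=\sum_{\theta\ \mathrm{mod}\ G}\left|\frac{\theta(1)}{|N|}\right|_K S(E_\theta/N,\beta_\theta)\,,
\end{align*}
where only the $\theta$ with $E=GE_\theta$ occur.

By Clifford theory, each $E$-stable $\chi$ lies over exactly one $G$-orbit of such $\theta$. The $E$-stable characters over $\theta$ are those of the modules $\Ind_{G_\theta}^G(Y_\theta\otimes Y_\psi)$, where $\psi$ runs over the $E_\theta$-stable elements of $\Irr_{\beta_\theta}(G_\theta/N)$. Under this bijection
\begin{align*}
\frac{\chi(1)}{|G|}=\frac{\theta(1)}{|N|}\cdot\frac{\psi(1)}{|G_\theta:N|}\,.
\end{align*}
Moreover $\Ind_{E_\theta}^E(Y_\theta\otimes Y_\psi)$ is an $\alpha\beta_\psi^{-1}$-representation extending $Y_\chi$, so $\beta_\chi=\beta_\psi$ in $\Br(K)$. The last sum is therefore $S(E,\alpha)$.
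\end{proof}

Suppose now that the kernel is an elementary abelian $\ell$-group $V$. Let $\widehat E$ be the extension of $E$ by $\Kb^\times$ defined by $\alpha$, and let $\widehat V$ be the preimage of $V$. Commutators in $\widehat V$ define a $\Gamma$-equivariant alternating pairing $V\times V\to\mu_\ell$.

If a section $s$ is given, we {\em normalize at $s$} by dividing $\alpha$ by the inflation of $s^*\alpha$. Then $\widehat E=\widehat V\rtimes\Gamma$. The sections of $E$ are the maps $xs$ with $x\in Z^1(\Gamma,V)$. The class of $(xs)^*\alpha$ is $\delta(x)$, where $\delta:H^1(K,V)\to\Br(K)$ is the connecting map of $1\to\Kb^\times\to\widehat V\to V\to1$. Hence
\begin{align}\label{eqn gauss}
Z(E,\alpha)=\frac1{|H^0(K,V)|}\sum_{x\in H^1(K,V)}\eps(\delta(x))\,.
\end{align}

\begin{lemma}\label{lem abelian}
If $\widehat V$ is abelian, then $(E,\alpha)$ is balanced.
\end{lemma}
\begin{proof}
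The elements of $\Irr_\alpha(V)$ are the retractions $\widehat V\to\Kb^\times$. Suppose that none is $E$-stable, so that $S=0$. If $E$ has no section, then $Z=0$. Otherwise normalize at a section. The extension of $\Gamma$-modules $\widehat V$ does not split, so its class $\eta\in\mathrm{Ext}^1_\Gamma(V,\Kb^\times)=H^1(K,V^*)$ is nonzero. Up to sign, $\delta$ is the cup product with $\eta$, a nonzero homomorphism by duality. Thus $Z=0$ by (\ref{eqn gauss}).

Suppose that some $\chi_0$ is $E$-stable. It has degree $1$, so $\alpha$ is cohomologous to the inflation of $\beta_{\chi_0}$, and we may assume that $\alpha=1$. Let $\xi\in H^2(K,V)$ be the class of $E$. The stable characters form the group $H^0(K,V^*)$, and $\beta_\chi$ is $\chi\cup\xi$ up to a fixed sign. If $\xi\ne0$, then $S=0$ by duality, and $Z=0$ because there is no section. If $\xi=0$, then $S=|H^2(K,V)|\,q^{v_p(|V|)}$ and $Z=|H^1(K,V)|/|H^0(K,V)|$. These agree by (\ref{eqn euler}).
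\end{proof}

\begin{corollary}\label{cor supersolvable}
If $G$ has a series of normal subgroups of $E$ with factors of prime order, then $(E,\alpha)$ is balanced.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem fubini} to the smallest nontrivial term $N$ of the series. The data $(E_{\bar s},\alpha)$ have cyclic kernel, so Lemma~\ref{lem abelian} applies to them. The data $(E_\theta/N,\beta_\theta)$ inherit the hypothesis, and are balanced by induction on $|G|$.
\end{proof}

Next suppose that the pairing on $V$ is nondegenerate and that the datum is normalized at a section. Then $V^*\cong V$, and $\Irr_\alpha(V)$ has a single element $\chi$, of degree $|V|^{1/2}$. The class $\delta(x)$ is represented by $(g,h)\mapsto\hat x_g\,{}^g\hat x_h\,\hat x_{gh}^{-1}$, for any continuous lift $\hat x$ of $x$. Lifting $x+y$ to $\hat x\hat y$ gives Zarhin's identity \cite{Z74}
\begin{align}\label{eqn quadratic}
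\delta(x+y)=\delta(x)+\delta(y)+y\cup x\,.
\end{align}
So Section~\ref{sec prelims}(b) applies to $\eps\circ\delta$. By (\ref{eqn euler}) and (\ref{eqn gauss}), the ratio $Z/S$ is
\begin{align}\label{eqn gamma}
\gamma=\eps(\beta_\chi)^{-1}\,|H^1(K,V)|^{-1/2}\sum_{x\in H^1(K,V)}\eps(\delta(x))\,.
\end{align}
If $V$ is moreover a simple $\Gamma$-module, then $H^0(K,V)=0$ since $\dim V\ge2$, and $H^2(K,V)=0$ by duality. In that case a section always exists.

\begin{lemma}\label{lem odd}
Suppose that $V$ is simple, that its pairing is nondegenerate, and that $\ell$ is odd. Then $(E,\alpha)$ is balanced.
\end{lemma}
\begin{proof}
Consider the automorphisms of $\widehat V$ that are trivial on $\Kb^\times$ and induce $-1$ on $V$. There is one, say $\iota$, because $\alpha|_V$ is cohomologous to a bilinear cocycle. The others are the $i_v\iota$ with $v\in V$, and $i_v\iota i_v^{-1}=i_{2v}\iota$. So $V$ permutes them simply transitively, and the stabilizer of $\iota$ in $E$ is the image of a section. We normalize at this section, so that $\iota$ commutes with $\Gamma$.

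First we show that $\beta_\chi=0$. On $\Kb_\alpha V=\mathrm{End}(Y_\chi)$, the involution $\iota$ is conjugation by some $J$, and $\mathrm{tr}(J)\,\mathrm{tr}(J^{-1})=\mathrm{tr}(\iota)=1$. Scale $J$ so that $\mathrm{tr}(J)=1$. Then the scalar $J^2$ is $1$. This $J$ is unique, so it commutes with the operators of $\Gamma$ on $Y_\chi$. Its eigenspaces are $\beta_\chi^{-1}$-representations of $\Gamma$ of the coprime dimensions $(\chi(1)\pm1)/2$. Hence $\beta_\chi=0$.

The elements of order dividing $\ell$ in $\widehat V$ form a $\Gamma$-stable extension of $V$ by $\mu_\ell$, so $\ell\delta=0$. The automorphism $\iota$ shows that $\delta(-x)=\delta(x)$, and (\ref{eqn quadratic}) gives $2\delta(x)=x\cup x$. To prove that $\gamma=1$, it now suffices to find a subgroup $\Lambda=\Lambda^\perp$ of $H^1(K,V)$. If $\ell\ne p$, then $H^1(K,V)=0$ by (\ref{eqn euler}). So let $\ell=p$.

Let $K'$ be the fixed field of the kernel of the action on $V$, and let $\Delta=\mathrm{Gal}(K'/K)$. The pairing shows that $\mu_p\subset K'$. Since $V$ is simple we have $O_p(\Delta)=1$, so $K'/K$ is tame. A minimal normal subgroup of the solvable group $\Delta$ is a $p'$-group without nonzero fixed points on $V$. Hence $H^1(\Delta,V)=0$, and the restriction map
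\begin{align*}
\res:H^1(K,V)\to H^1(K',V)=V'\otimes K'^\times/K'^{\times p}\,,\qquad V'=\Hom(\mu_p,V)\,,
\end{align*}
is injective. The pairing on the right is the tensor product of a nondegenerate form on $V'$ and the Hilbert symbol.

Let $\mathfrak m$ be the maximal ideal of $K'$, let $e$ be its absolute ramification index, and put $c=pe/(p-1)$. Let $U^j$ be the image of $1+\mathfrak m^j$ in $K'^\times/K'^{\times p}$. We use the following standard facts \cite[Chapters I, III and IV]{FV02}. For $0<j<c$, the quotient $U^j/U^{j+1}$ is trivial if $p\mid j$, and is $\mathfrak m^j/\mathfrak m^{j+1}$ otherwise. The group $U^c$ consists of the unramified classes and is isomorphic to $\mu_p$. Finally $(U^j)^\perp=U^{c+1-j}$ for $1\le j\le c$, since $U^j$ consists of the classes whose Kummer extension has conductor exponent at most $c+1-j$.

Put $j=\lfloor c/2\rfloor+1$. If $c$ is even, then $p$ divides $c/2$, so $U^{c/2}=U^j$. Thus $(U^j)^\perp=U^j$ for both parities of $c$, and $M=V'\otimes U^j$ satisfies $M^\perp=M$. A Sylow $p$-subgroup of $\Delta$ acts faithfully on the residue field, so each $\mathfrak m^n/\mathfrak m^{n+1}$ is a projective $\FF_p\Delta$-module. Therefore $M$ has a filtration whose factors are projective or isomorphic to $V$. It follows that $\widehat H^0(\Delta,M)=0$, that is, $M^\Delta=\res(\cor M)$. As $\res$ is injective, we get
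\begin{align*}
\cor M=\res^{-1}(M)=\res^{-1}(M^\perp)=(\cor M)^\perp\,,
\end{align*}
the last equality by the projection formula. So $\Lambda=\cor M$ has the required property.
\end{proof}

For $\ell=2$ we use a global argument. It is modelled on Deligne's construction of local constants \cite{De73}; the isotropic subgroup in it is the one used for Selmer groups in \cite{PR12}.

\begin{lemma}\label{lem even}
Suppose that $V$ is simple, that its pairing is nondegenerate, and that $\ell=2$. Then $(E,\alpha)$ is balanced.
\end{lemma}
\begin{proof}
Normalize at a section. The set $H=\{h\in\widehat V\mid h^4=1\}$ is a $\Gamma$-stable subgroup and an extension of $V$ by $\mu_4$. So the sum in (\ref{eqn gamma}) lies in $\ZZ[i]$. Its norm is a power of $2$, so it is a unit times a power of $1+i$. Since $\chi(1)$ kills $\beta_\chi$, the number $\gamma$ is a root of unity of $2$-power order. We show that its order is also odd.

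Let $K'/K$ be a finite Galois extension, with group $\Delta$, through which $\Gamma$ acts on $H$. It contains $\mu_4$. Choose a dense $\Delta$-stable number field $F_1\subset K'$ that contains $\mu_4$ and an imaginary quadratic subfield of $\QQ_p$. Then $F=F_1^\Delta$ is totally imaginary, $\mathrm{Gal}(F_1/F)=\Delta$, and $K$ is the completion of $F$ at a place $v_0$. The group $\Gamma_F$ acts on $H$ through $\Delta$, and in the natural way on $\mu_4$. The central product of $H$ and $\overline F^\times$ therefore defines a normalized datum over $F$, with a class $\beta\in\Br(F)$. For every finite place $w$ of a finite extension of $F$ we obtain a local datum, and a number $\gamma_w$ by (\ref{eqn gamma}).

Let $\Sigma$ consist of $v_0$, the places above $2$, the places ramified in $F_1$, and those at which $\beta\ne0$. Let $m$ be the odd part of $|\Delta|$. For $v\in\Sigma\setminus\{v_0\}$, let $F_v^+/F_v$ be the extension fixed by a Sylow $2$-subgroup of a decomposition group at $v$ in $\Delta$. Its degree divides $m$. By weak approximation and Krasner's lemma, there is an extension $F'/F$ of degree $m$ in which $v_0$ splits completely and such that $F'\otimes_FF_v$ is a power of $F_v^+$ for all other $v\in\Sigma$. (To make $F'$ a field, require one further place to be inert.) Let $\Sigma'$ be the set of places of $F'$ above $\Sigma$.

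By the Poitou--Tate theorem, the image $\Lambda$ of $H^1(\Gamma_{F',\Sigma'},V)$ in $\bigoplus_{w\in\Sigma'}H^1(F'_w,V)$ satisfies $\Lambda=\Lambda^\perp$. For $x$ in the global group, $\delta(x)$ comes from $H^2(\Gamma_{F',\Sigma'},\mu_4)$. It vanishes at each place outside $\Sigma'$, because $H^2(\widehat\ZZ,\mu_4)=0$. By the reciprocity law for the Brauer group, $\prod_{w\in\Sigma'}\eps(\delta(x_w))=1$. For the same reason $\prod_{w\in\Sigma'}\eps(\beta_w)=1$. Section~\ref{sec prelims}(b) now gives
\begin{align*}
\prod_{w\in\Sigma'}\gamma_w=1\,.
\end{align*}
If $w$ does not lie above $v_0$, its Galois group acts on $V$ through a $2$-group and so stabilizes a complete flag. Then $\gamma_w=1$ by Corollary~\ref{cor supersolvable}, which holds in every residue characteristic. At each of the $m$ places above $v_0$ we have $\gamma_w=\gamma$. Hence $\gamma^m=1$, and $\gamma=1$.
\end{proof}

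{\em Proof of Theorem~\ref{thm twisted}:}
We use induction on $|G|$. By Lemma~\ref{lem fubini} we may assume that $G$ is a minimal normal subgroup of $E$. Then $G$ is elementary abelian and simple as a $\Gamma$-module. The radical of its pairing is a submodule, so one of Lemmas~\ref{lem abelian}, \ref{lem odd} and \ref{lem even} applies.
\qed

\medskip
{\em Proof of Theorem~\ref{thm formula} and Corollary~\ref{cor count}:}
Apply Theorem~\ref{thm twisted} to $(G\times\Gamma,1)$. The sections are the homomorphisms $\Gamma\to G$, and the stable characters are those in $\Irr_K(G)$. The class $\beta_\chi$ is that of $A_\chi$ or of its opposite, according to the sign convention for $\Br(K)$. Since $A_{\overline\chi}\cong A_\chi^{\mathrm{op}}$, the sum does not depend on this convention. The corollary follows by M\"obius inversion, as each extension with group $G$ arises from $|\Aut(G)|$ surjections.
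\qed

\section{The mass of a block}\label{sec mass}

Let $G$ be a finite group and $L$ a finite $p$-group. Consider the pairs $(\pi,t)$ where $\pi:L\to G$ is an injective homomorphism and $t\in N_G(\pi(L))$. The {\em type} of $(\pi,t)$ is $\pi^{-1}i_t\pi\in\Aut(L)$. The group $G$ acts on these pairs by conjugation. For a $p'$-element $u\in\Aut(L)$, let $M_{L,u}(G)$ be the space of $G$-invariant $\FF$-valued functions supported on the pairs of type $u$ in which $t$ is a $p'$-element. The group $\Aut(L)$ acts on $\bigoplus_uM_{L,u}(G)$ by $(\varphi h)(\pi,t)=h(\pi\varphi,t)$. For $A\le\Aut(L)$ put $G_{\pi,A}=\{g\in G\mid i_g\pi\in\pi A\}$.

Let $b$ be a block idempotent of $kG$ and write $P=\pi(L)$. Let $\sum_yb_P(y)y$ be the central idempotent of $\FF C_G(P)$ that corresponds to $\br_P(b)$. Define
\begin{align*}
(b\cdot h)(\pi,t)=\sum_{y\in C_G(P)}b_P(y)\,h(\pi,yt)\,.
\end{align*}
For $C_G(P)\le H\le N_G(P)$, this operation projects the class functions of $H$ onto the span of the characters that belong to $\br_P(b)$. It preserves the class functions supported on $p'$-elements, which are spanned by the characters of the indecomposable projective modules, and its rank on them is $l(kH\br_P(b))$.

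For $h\in M_{L,u}(G)$, the function $h(\pi,-)$ is a class function of $G_{\pi,\langle u\rangle}$. Indeed, it is $C_G(P)$-invariant, and this group equals $C_G(P)\langle t\rangle$ for each $t$ in the support. So the blocks act on $M_{L,u}(G)$ as orthogonal projections with sum $1$. They commute with $\Aut(L)$. We put
\begin{align*}
M_{L,u}(G,b)=b\cdot M_{L,u}(G)\,,\qquad X_b(L,u,\varphi)=\mathrm{tr}\big(\varphi\mid M_{L,u}(G,b)\big)\,,
\end{align*}
where $\varphi\in\Aut(L)$ commutes with $u$. Sums over $(u,\varphi)$ will always run over such commuting pairs, with $u$ a $p'$-element. Note that $X_b(1,1,1)=l(kGb)$. Counting the $G$-orbits fixed by $\varphi$ gives
\begin{align}\label{eqn triples}
\sum_bX_b(L,u,\varphi)=\frac1{|G|}\,\big|\{(\pi,t,s)\mid t\in G_{p'},\ s\in C_G(t),\ i_t\pi=\pi u,\ i_s\pi=\pi\varphi\}\big|\,.
\end{align}
The proof of Lemma~\ref{lem invariance} identifies $M_{L,u}(G,b)$ with a direct summand of the value at $L\rtimes\langle u\rangle$ of the functor of $b$, written with $G$ on the left.

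\begin{definition}\label{def mass}
Let $K$ be large for $G$. The {\em mass} of $b$ over $K$ is
\begin{align*}
\mu_K(G,b)=\sum_UX_b(W/U,\tau,\phi)\,,
\end{align*}
where $U$ runs over the open subgroups of $W$ that are normal in $\Gamma$ and such that $\tau$ and $\phi$ induce commuting automorphisms of $W/U$.
\end{definition}

Only finitely many terms are nonzero, because these have $|W/U|\le|G|$ and $\Gamma$ has finitely many homomorphisms to $L\rtimes\Aut(L)$ for each $L$.

\begin{lemma}\label{lem md}
One has
\begin{align*}
m_d(b)=\sum_L\frac1{|\Aut(L)|}\sum_{(u,\varphi)}X_b(L,u,\varphi)\sum_\sigma(-1)^{|\sigma|}\,\big|\Irr^d(Q_0)^{\langle u,\varphi\rangle}\big|\,,
\end{align*}
where $L$ runs over the finite $p$-groups up to isomorphism, and $\sigma$ over the chains $Q_0<\dots<Q_n=L$ stable under $u$ and $\varphi$.
\end{lemma}
\begin{proof}
Let $A\le\Aut(L)$. The $A$-fixed points of $\bigoplus_{u\in A_{p'}}M_{L,u}(G)$ are the $G\times A$-invariant functions on the pairs $(\pi,t)$ in which $t$ is a $p'$-element of $G_{\pi,A}$. The stabilizer of $\pi$ in $G\times A$ projects isomorphically onto $G_{\pi,A}$. So this space is the direct sum, over the $G\times A$-orbits of injections $\pi$, of the class functions on the $p'$-elements of $G_{\pi,A}$. Applying $b$ and taking dimensions, we obtain
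\begin{align*}
\frac1{|A|}\sum_{(u,\varphi)\in A\times A}X_b(L,u,\varphi)=\sum_{\pi\ \mathrm{mod}\ G\times A}l\big(kG_{\pi,A}\,\br_{\pi(L)}(b)\big)\,.
\end{align*}
Let $(\sigma,\theta)$ run over the $\Aut(L)$-orbits of pairs in which $\sigma$ ends in $L$ and $\theta\in\Irr^d(Q_0)$, and take for $A$ the stabilizer of $(\sigma,\theta)$. As $L$, $(\sigma,\theta)$ and $\pi$ vary, the image of $(\sigma,\theta)$ under $\pi$ runs once over the $G$-orbits in the definition of $m_d(b)$. Its stabilizer is $G_{\pi,A}$. Summing with signs gives the result.
\end{proof}

Call $(u,\varphi)$ {\em relevant} if $X_b(L,u,\varphi)\ne0$. The space $M_{L,u}(G,b)$ is a direct sum over the $G$-classes of injections $\pi$, and $\varphi$ permutes the summands. So for a relevant pair there is an injection $\pi$ under which both $u$ and $\varphi$ are induced by elements of $G$. If $K$ is large, then $f\equiv1$ modulo $|G|_{p'}$, and hence $u^f=u$. A relevant pair is then the same as an action $a:T\to\Aut(L)$ with $a(\tau)=u$ and $a(\phi)=\varphi$. We write $X_b(a)$ for $X_b(L,u,\varphi)$. For a stable subgroup $Q$ of $L$, let $n(a,Q)$ be the number of $T$-equivariant homomorphisms $W\to Q$.

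\begin{lemma}\label{lem average}
Let $K$ be large for $G$, and let $\sigma$ be a chain from $Q$ to $L$. As $a$ runs over the relevant pairs that stabilize $\sigma$, one has
\begin{align*}
\sum_aX_b(a)\,n(a,Q)=\sum_aX_b(a)\sum_{\theta\in\Irr(Q)^{a(T)}}q^{d(\theta)}\,.
\end{align*}
\end{lemma}
\begin{proof}
Fix $a=(u,\varphi)$. A cocycle $c\in Z^1(T,Q)$ defines a twisted action $a^c(x)=i_{c(x)}a(x)$ on $L$, which again stabilizes $\sigma$. By the Schur--Zassenhaus theorem, the lifts of $\tau$ of order prime to $p$ in $Q\rtimes T$ form one $Q$-conjugacy class, of size $|Q:C_Q(u)|$. The cocycles with $c(\tau)=1$ correspond to the elements $y=c(\phi)$ of $C_Q(u)$. Hence $|Z^1(T,Q)|=|Q|$, and each $a^c$ is conjugate to a pair $(u,i_y\varphi)$ with $y\in C_Q(u)$.

Such an automorphism $i_y$ acts trivially on $M_{L,u}(G)$, because $\pi(y)$ conjugates $(\pi,t)$ to $(\pi i_y,t)$. Thus $X_b(a^c)=X_b(a)$. The map $(a,c)\mapsto(a^c,c^{-1})$ is an involution, so
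\begin{align*}
\sum_aX_b(a)\,n(a,Q)=\sum_aX_b(a)\,\frac1{|Q|}\sum_cn(a^c,Q)\,.
\end{align*}
Let $\Gamma$ act on $Q$ through $a$. A section of $Q\rtimes\Gamma$ is determined by its restrictions to $T$ and $W$, and there are $\sum_cn(a^c,Q)$ sections. By Theorem~\ref{thm twisted},
\begin{align*}
\frac1{|Q|}\sum_cn(a^c,Q)=\sum_{\theta\in\Irr(Q)^{a(T)}}\eps(\beta_\theta)\,q^{d(\theta)}\,.
\end{align*}

It remains to show that $\beta_\theta=0$. Form the quotient $B=Q\rtimes(\langle u\rangle\times\langle\varphi\rangle)$ of $Q\rtimes\Gamma$, with an external direct product. The canonical extension of $\theta$ to $Q\rtimes\langle u\rangle$ is $\varphi$-stable, so it extends to $B$. Identify $L$ with a subgroup of $G$ on which $u$ and $\varphi$ are induced by $G$, and let $C\le N_G(L)$ be the preimage of $\langle u,\varphi\rangle$. The group $Q\rtimes C$ embeds in $G\times G$ by $(x,g)\mapsto(xg,g)$. It follows that the exponent of $Q\rtimes\langle u,\varphi\rangle$, and hence that of $B$, divides $|G|$. By Brauer's theorem the extension of $\theta$ is realized over $K$. Extending scalars gives a semilinear representation of $Q\rtimes\Gamma$ on $Y_\theta$ with trivial cocycle.
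\end{proof}

The next argument is the cancellation of Kn\"orr and Robinson \cite{KR89}; compare \cite{R96} and \cite{BBY25a}.

\begin{lemma}\label{lem cancel}
If Alperin's weight conjecture holds for all blocks, then $m_d(b)=w_d(b)$ for all $b$ and $d$.
\end{lemma}
\begin{proof}
Expand each term of $m_d(b)$ by (\ref{eqn awc}). This gives a sum over the $G$-orbits of triples $(\sigma,\theta,R)$, where $R$ is a $p$-subgroup of $G_{\sigma,\theta}$. As $Q_0$ is normal in $G_{\sigma,\theta}$, only the $R\ge Q_0$ contribute. The triples with $R=Q_0$ give $w_d(b)$.

For $R>Q_0$, let $j$ be maximal with $R\not\le Q_j$. Delete $RQ_j$ from $\sigma$ if it is a term, and insert it otherwise. This is a $G$-equivariant involution which changes the parity of $|\sigma|$. It preserves $Q_0$, the group $N_{G_{\sigma,\theta}}(R)$ and the idempotent $\br_R(b_\sigma)=\br_{RQ_n}(b)$. So these triples cancel.
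\end{proof}

{\em Proof of Theorem~\ref{thm mass}:}
(i) Since $K$ is large, the images of $\tau$ and $\phi$ under any homomorphism $\rho:\Gamma\to G$ commute. So the triples in (\ref{eqn triples}) for $(W/U,\tau,\phi)$ correspond to the $\rho$ with $W\cap\ker\rho=U$. This proves the first assertion.

Let $n^*(a,L)$ be the number of equivariant surjections $W\to L$. Each $U$ with $W/U\cong L$ is the kernel of $|\Aut(L)|$ surjections, and each of these determines $a$. Hence
\begin{align*}
\mu_K(G,b)=\sum_L\frac1{|\Aut(L)|}\sum_aX_b(a)\,n^*(a,L)\,.
\end{align*}
M\"obius inversion in the poset of stable subgroups of $L$ gives $n^*(a,L)=\sum_\sigma(-1)^{|\sigma|}n(a,Q_0)$, where $\sigma$ runs over the stable chains that end in $L$. Now apply Lemma~\ref{lem average} to each chain, and then Lemma~\ref{lem md}.

\smallskip
(ii) Large fields have unbounded degree. By (i), a block satisfies (\ref{eqn block}) for all large $K$ if and only if $m_d(b)=|\Irr^d(G,b)|$ for all $d$. If this holds for all blocks, then the case $d=0$ gives Alperin's weight conjecture. The ordinary weight conjecture also implies Alperin's. Under either hypothesis Lemma~\ref{lem cancel} gives $m_d=w_d$, so the two hypotheses are equivalent. The equivalence with Dade's projective conjecture is \cite{E04}.
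\qed

\medskip
{\em Proof of Corollary~\ref{cor cases}:}
By \cite{O26} and Lemma~\ref{lem cancel} we have $m_d=w_d$, which gives the first assertion of (i). Alperin's conjecture gives $m_0(b)=|\Irr^0(G,b)|$, and by a theorem of Robinson it also gives $\sum_dw_d(b)=|\Irr(G,b)|$; see \cite{R96,R04} and \cite[Section~2]{KLLS19}. So the difference of the two sides of (\ref{eqn block}) is an integer polynomial in $q$ that vanishes at $0$ and $1$. This is (ii).

If the defect groups are abelian of order $p^a$, then $w_d(b)=0$ for $d\ne a$ by \cite[Section~2]{KLLS19}, and $\Irr^d(G,b)$ is empty for $d\ne a$ by \cite{KM13}. The polynomial is then zero. For $p$-solvable groups the ordinary weight conjecture is a theorem of Robinson; see \cite{R00} and \cite[Section~2]{KLLS19}.

For (iii), let $P$ be a Sylow $p$-subgroup of $G$, of order $p^a$, and let $N=N_G(P)$. The leading coefficient of the left side of (\ref{eqn formula}) is $\sum_bm_a(b)=\sum_\lambda|\Irr(N_\lambda/P)|$, where $\lambda$ runs over the $N$-orbits of linear characters of $P$. This is $|\Irr^a(N)|$, which equals $|\Irr^a(G)|$ by the McKay conjecture, proved in \cite{CS26}.
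\qed

\begin{Remark}
Fields that are not large account for the Galois refinements. Suppose that (\ref{eqn formula}) holds for all subgroups of $G$ and all $K$. Let $\sigma$ run over the $G$-orbits of chains with $Q_0=1$. In the sum $\sum_\sigma(-1)^{|\sigma|}|\Hom(\Gamma,G_\sigma)|/|G_\sigma|$, the homomorphisms with $\rho(W)\ne1$ cancel, by the involution of Lemma~\ref{lem cancel} with $R=\rho(W)$. So this sum is bounded independently of $K$.

Fix $g\in\Gamma_{\QQ_p}$, and let $K$ increase through the finite subextensions of the fixed field of $g$. No Sylow subgroup of $\Gamma_{\QQ_p}$ is virtually procyclic, so $[K:\QQ_p]$ becomes divisible by any given integer. Eventually $\Irr_K$ is the set of $g$-fixed characters and $\eps_K=1$. Letting $q\to\infty$ gives
\begin{align*}
\sum_\sigma(-1)^{|\sigma|}\,|\Irr^d(G_\sigma)^g|=0\quad\text{for all }d>0\,.
\end{align*}
This is the block-free form of Dade's conjecture with Navarro's Galois action.
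\end{Remark}

\section{Stable functorial equivalences and fusion systems}\label{sec stable}

\begin{lemma}\label{lem invariance}
If $(G,b)$ and $(H,c)$ are stably functorially equivalent over $\FF$, then $X_b(L,u,\varphi)=X_c(L,u,\varphi)$ whenever $L\ne1$.
\end{lemma}
\begin{proof}
Put $J=L\rtimes\langle u\rangle$. If $(\pi,t)$ has type $u$, then $(t,u)$ normalizes the subgroup $\Delta_\pi=\{(\pi(x),x)\mid x\in L\}$ of $G\times J$. For a diagonal $p$-permutation $(kG,kJ)$-bimodule $Y$, let $h_Y(\pi,t)$ be the character value at $(t,u)$ of the $p$-permutation lift of $Y[\Delta_\pi]$ to characteristic $0$. If $t$ is a $p'$-element, this is a species of $Y$. Otherwise it is zero, because the $p$-part $(t_p,1)$ of $(t,u)$ lies in no twisted diagonal subgroup. So $h_Y\in M_{L,u}(G)$. Since $(bY)[\Delta_\pi]=\br_{\pi(L)}(b)\,Y[\Delta_\pi]$, we have $h_{bY}=b\cdot h_Y$.

Let $e\in\FF T(J)$ be the primitive idempotent of the pair $(L,u)$. It acts on $\FFTD(G,J)$ by inflation to $G\times J$ and tensor product over $k$. Its image consists of the functions supported on the conjugates of the pairs $(\Delta_\pi,(t,u))$. Two such pairs are $G\times J$-conjugate only if they are $G$-conjugate. Indeed, an element of $C_J(u)$ has the form $xu^j$ with $x\in C_L(u)$, and $(\pi(x)t^j,xu^j)$ fixes the pair. Therefore $Y\mapsto h_Y$ is an isomorphism
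\begin{align*}
e\cdot b\FFTD(G,J)\cong M_{L,u}(G,b)\,.
\end{align*}
Under it, $\varphi$ acts by twisting along the automorphism of $J$ that extends $\varphi$ and fixes $u$.

Take $\omega$ and $\omega'$ as in Section~\ref{sec prelims}(e). Composition with them on the left commutes with $e$ and with this twist. The composite of a projective bimodule and a diagonal one is projective, and is killed by $e$ because $L\ne1$. So $\omega$ and $\omega'$ induce inverse $\varphi$-equivariant isomorphisms between $M_{L,u}(H,c)$ and $M_{L,u}(G,b)$.
\end{proof}

{\em Proof of Theorem~\ref{thm stable}:}
(i) Let $(G,b)$ and $(H,c)$ be stably functorially equivalent. For $d=0$, the term $L=1$ in Lemma~\ref{lem md} is $l(kGb)$. By Lemma~\ref{lem invariance},
\begin{align*}
m_0(b)-l(kGb)=m_0(c)-l(kHc)\,.
\end{align*}
The blocks have isomorphic defect groups by \cite[Theorem~1.2(ii)]{BY23}. By \cite{O26}, the numbers $m_0(b)$ and $m_0(c)$ are both $1$ if these groups are trivial, and both $0$ otherwise. Hence $l(kGb)=l(kHc)$, and the blocks are functorially equivalent by \cite[Theorem~1.2(i)]{BY23}. Now $X_b=X_c$ for all $L$, so the masses agree.

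\smallskip
(ii) Choose a prime $r\ge5$ different from $p$. Let $E_1$ and $E_2$ be the groups $\FF_r^4\rtimes C_r$ in which a generator of $C_r$ acts by a unipotent matrix of Jordan type $(3,1)$ and $(2,2)$, respectively. They have exponent $r$ and nilpotency classes $3$ and $2$. In both groups the center has order $r^2$, the other elements of $\FF_r^4$ have centralizers of order $r^4$, and the remaining elements have centralizers of order $r^3$. So they have the same number of commuting pairs.

It follows that $E_1$ and $E_2$ admit the same number of homomorphisms from $\ZZ^2$ with any given kernel. This number is $1$ for the kernel $\ZZ^2$ and $r^5-1$ for each kernel of index $r$, and all other homomorphisms have kernel $r\ZZ^2$.

Let $D_j=\FF_pE_j$ be the regular module and put $G_j=D_j\rtimes E_j$. Since $C_{G_j}(D_j)=D_j$, the algebra $kG_j$ is a single block. The automorphism group of $D_j$ in its fusion system is $E_j$, so the two fusion systems are not isomorphic.

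Sort the triples $(\pi,t,s)$ in (\ref{eqn triples}) by the image $(\bar t,\bar s)$ of $(t,s)$ in $E_j$. The triples over $(\bar t,\bar s)$ lie in $D_j\rtimes\langle\bar t,\bar s\rangle$, and $D_j$ is a free $\FF_p\langle\bar t,\bar s\rangle$-module of dimension $r^5$. Their number therefore depends only on the kernel of the homomorphism $\ZZ^2\to E_j$ given by $(\bar t,\bar s)$. Hence $M_{L,u}(G_1)$ and $M_{L,u}(G_2)$ have the same character for every $(L,u)$.

By \cite[Corollary~7.4]{BY22}, as recalled in \cite[Section~5(b)]{BY23}, the multiplicity of the simple functor $S_{L,u,V}$ in the functor of a group $G$ is $\sum\dim V^{N_G(P,t)}$. The sum runs over the $G$-classes of pairs $(P,t)=(\pi(L),t)$, where $(\pi,t)$ has type $u$ and $t$ is a $p'$-element. By Frobenius reciprocity this is the multiplicity of $V$ in the permutation module $M_{L,u}(G)$. The functors of $G_1$ and $G_2$ are semisimple \cite[Corollary~6.15]{BY22} and have the same multiplicities, so they are isomorphic.
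\qed

\begin{thebibliography}{KLLS19}

\bibitem[BG25]{BG25}{\sc O.~Ben-Bassat, N.~Gropper:} Arithmetic field theory via pro-$p$ duality groups. arXiv:2504.19078.

\bibitem[BBY25a]{BBY25a}{\sc R.~Boltje, S.~Bouc, D.~Y\i lmaz:} On Alperin's conjecture and functorial equivalence of blocks. arXiv:2507.20314.

\bibitem[BBY25b]{BBY25b}{\sc R.~Boltje, S.~Bouc, D.~Y\i lmaz:} Functorial equivalence classes of $2$-blocks of tame representation type. arXiv:2509.14682.

\bibitem[BT10]{BT10}{\sc S.~Bouc, J.~Th\'evenaz:} The primitive idempotents of the $p$-permutation ring. {\sl J. Algebra} {\bf 323} (2010), 2905--2915.

\bibitem[BY22]{BY22}{\sc S.~Bouc, D.~Y\i lmaz:} Diagonal $p$-permutation functors, semisimplicity, and functorial equivalence of blocks. {\sl Adv. Math.} {\bf 411} (2022), 108799.

\bibitem[BY23]{BY23}{\sc S.~Bouc, D.~Y\i lmaz:} Stable functorial equivalence of blocks. arXiv:2303.06976.

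\bibitem[CS26]{CS26}{\sc M.~Cabanes, B.~Sp\"ath:} The McKay conjecture on character degrees. {\sl Ann. of Math.} {\bf 203} (2026), 933--1032.

\bibitem[Da94]{Da94}{\sc E.~C.~Dade:} Counting characters in blocks, II. {\sl J. Reine Angew. Math.} {\bf 448} (1994), 97--190.

\bibitem[De73]{De73}{\sc P.~Deligne:} Les constantes des \'equations fonctionnelles des fonctions $L$. {\sl Lecture Notes in Math.} {\bf 349} (1973), 501--597.

\bibitem[E04]{E04}{\sc C.~W.~Eaton:} The equivalence of some conjectures of Dade and Robinson. {\sl J. Algebra} {\bf 271} (2004), 638--651.

\bibitem[FV02]{FV02}{\sc I.~B.~Fesenko, S.~V.~Vostokov:} Local fields and their extensions. Second edition, Amer. Math. Soc., 2002.

\bibitem[I55]{I55}{\sc K.~Iwasawa:} On Galois groups of local fields. {\sl Trans. Amer. Math. Soc.} {\bf 80} (1955), 448--469.

\bibitem[KLLS19]{KLLS19}{\sc R.~Kessar, M.~Linckelmann, J.~Lynd, J.~Semeraro:} Weight conjectures for fusion systems. {\sl Adv. Math.} {\bf 357} (2019), 106825.

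\bibitem[KM13]{KM13}{\sc R.~Kessar, G.~Malle:} Quasi-isolated blocks and Brauer's height zero conjecture. {\sl Ann. of Math.} {\bf 178} (2013), 321--384.

\bibitem[KR89]{KR89}{\sc R.~Kn\"orr, G.~R.~Robinson:} Some remarks on a conjecture of Alperin. {\sl J. London Math. Soc.} {\bf 39} (1989), 48--60.

\bibitem[N04]{N04}{\sc G.~Navarro:} The McKay conjecture and Galois automorphisms. {\sl Ann. of Math.} {\bf 160} (2004), 1129--1140.

\bibitem[NSW08]{NSW08}{\sc J.~Neukirch, A.~Schmidt, K.~Wingberg:} Cohomology of number fields. Second edition, Springer, 2008.

\bibitem[O26]{O26}{\sc OpenAI:} The blockwise Alperin weight conjecture. Preprint, 23 September 2026, {\tt github.com/openai/math}.

\bibitem[PR12]{PR12}{\sc B.~Poonen, E.~Rains:} Random maximal isotropic subspaces and Selmer groups. {\sl J. Amer. Math. Soc.} {\bf 25} (2012), 245--269.

\bibitem[R96]{R96}{\sc G.~R.~Robinson:} Local structure, vertices and Alperin's conjecture. {\sl Proc. London Math. Soc.} {\bf 72} (1996), 312--330.

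\bibitem[R00]{R00}{\sc G.~R.~Robinson:} Dade's projective conjecture for $p$-solvable groups. {\sl J. Algebra} {\bf 229} (2000), 234--248.

\bibitem[R04]{R04}{\sc G.~R.~Robinson:} Weight conjectures for ordinary characters. {\sl J. Algebra} {\bf 276} (2004), 761--775.

\bibitem[Roe19]{Roe19}{\sc D.~Roe:} The inverse Galois problem for $p$-adic fields. {\sl Open Book Ser.} {\bf 2} (2019), 393--409.

\bibitem[S47]{S47}{\sc I.~R.~Shafarevich:} On $p$-extensions. {\sl Mat. Sbornik} {\bf 20(62)} (1947), 351--363.

\bibitem[T17]{T17}{\sc A.~Turull:} Refinements of Dade's projective conjecture for $p$-solvable groups. {\sl J. Algebra} {\bf 474} (2017), 424--465.

\bibitem[Y95]{Y95}{\sc M.~Yamagishi:} On the number of Galois $p$-extensions of a local field. {\sl Proc. Amer. Math. Soc.} {\bf 123} (1995), 2373--2380.

\bibitem[Z74]{Z74}{\sc Yu.~G.~Zarhin:} Noncommutative cohomology and Mumford groups. {\sl Mat. Zametki} {\bf 15} (1974), 415--419.

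\end{thebibliography}
\end{document}
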